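\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\del}{\partial}
\newenvironment{restate}[1]
{\par\medskip\noindent{\bf Theorem~\ref{#1}.}\ \itshape}{\par\medskip}

\begin{document}

\title{Overtwisted covers of Liouville fillable contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every odd dimension at least five we construct closed tight contact
manifolds which are neither universally tight nor virtually overtwisted.
A finitely presented group is the fundamental group of such a manifold if
and only if it is not residually finite. More generally, we prescribe the
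fundamental group of a Liouville fillable contact manifold together with the
set of its tight covers. The proof combines a Liouville structure on the
product of any Liouville domain with a closed surface, and a tight solid
torus all of whose proper covers are overtwisted.
\end{abstract}

\maketitle

\section{Introduction and summary}

Tightness of a contact structure need not survive passage to a covering
space. A tight structure is called {\em universally tight} if its lift to the
universal cover is tight, and {\em virtually overtwisted} if its lift to some
finite cover is overtwisted. In dimension three the second behavior is common,
even among Stein fillable manifolds \cite{Gom98,Gir00,Hon00}. Moreover, on a
closed 3-manifold there is no third possibility. The reason, observed in
\cite{Hon00}, is that 3-manifold groups are residually finite, which follows
from geometrization \cite{Hem87}.

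Since the work of Borman, Eliashberg, and Murphy \cite{BEM15}, these
notions make sense in all odd dimensions. Gironella \cite{Giro20} showed that
virtually overtwisted manifolds exist in each of them. His examples are
weakly fillable contact structures on products of a 3-manifold with surfaces.
On the other hand, from dimension five on, a Stein filling forces universal
tightness (see Corollary~\ref{weinstein}). This leaves two basic questions,
both of which, to our knowledge, have been open:
\begin{enumerate}
\item Is every closed tight contact manifold either universally tight or
virtually overtwisted?
\item In dimension at least five, does a strong filling, or at least an
exact one, force universal tightness?
\end{enumerate}

We answer both in the negative, in every odd dimension at least five.
For a subgroup $H$ of $\pi_1(M)$, write $M_H$ for the corresponding connected
cover, with the lifted contact structure.

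\begin{restate}{main}
Let $n\geq 2$, let $G$ be a finitely presented group, and let $N$ be the
normal closure of a finite subset of $G$. There is a closed, connected,
Liouville fillable contact manifold $M^{2n+1}$ with $\pi_1(M)=G$ such that,
for every subgroup $H$ of $G$,
\[
M_H \text{ is tight}\quad\Longleftrightarrow\quad N\subset H.
\]
Every tight finite cover of $M$ is Liouville fillable.
\end{restate}

For $N=G$ this gives a Liouville fillable manifold, with any fundamental
group, all of whose proper covers are overtwisted. Another choice of $N$
determines exactly when the three-dimensional dichotomy persists.

\begin{restate}{dichotomy}
Let $n\geq 2$ and let $G$ be finitely presented. If $G$ is residually finite,
then every closed tight contact $(2n+1)$-manifold with fundamental group $G$
is universally tight or virtually overtwisted. If it is not, then there is a
closed contact $(2n+1)$-manifold with fundamental group $G$ whose finite
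covers are all Liouville fillable and whose universal cover is overtwisted.
\end{restate}

The difficulty lies in the filling. We need loops which are essential in the
boundary but die in the interior, and this does not happen for Stein
domains of real dimension at least six. Nor does it help to multiply a
four-dimensional example by a disc, since the loops then die in the new
boundary. We multiply by a {\em closed} surface instead. Below, $D_R$ is the
closed disc of radius $R$, with polar coordinates $(\rho,\theta)$.

\begin{restate}{product}
Let $(W,\lambda)$ be a Liouville domain, let $\alpha=\lambda|_{\del W}$,
and let $R>0$. There exist a closed connected oriented surface $\Sigma$
containing a copy of $D_R$, and a 1-form making $W\times\Sigma$ a Liouville
domain, which restricts to $\alpha+\rho^2d\theta$ on $\del W\times D_R$.
\end{restate}

Contact structures on products with closed surfaces are due to Bourgeois
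\cite{Bou02}. It was known that $W\times\Sigma$ serves as a {\em weak} filling
for such structures \cite{MNW13,Giro20}, and that one obtains Stein fillings
when $W$ is subcritical and $\Sigma$ is a torus \cite{LMN19}. Our form is a
fat connection in the sense of Weinstein \cite{Wei80} (see also
\cite{Ler04}). The use of branched covers to enlarge the neighborhood of a
contact submanifold comes from Niederkr\"uger and Presas \cite{NP10}, and the
idea of raising the dimension of a virtually overtwisted manifold in this way
is Gironella's \cite{Giro20}. What is new here is that the filling can be made
exact, and that all covers, finite or not, can be controlled.

Section~\ref{background} states the results from the literature on which we
rely. The three-dimensional example is built in \S\ref{tube}, and
Theorem~\ref{product} is proved in \S\ref{products}. A criterion for the
tightness of infinite covers is the subject of \S\ref{handles}. These
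ingredients are assembled in \S\ref{proofs}.

\section{Overtwisted structures and Liouville domains}\label{background}

All contact structures are cooriented; a general reference is \cite{Gei08}.
A contact manifold of dimension $2n+1$ is {\em overtwisted} if it contains an
embedded copy of a certain model germ of contact structure along a compact
$2n$-disc \cite{BEM15}, and is {\em tight} otherwise. For $n=1$ this is the
classical notion. We will not need the model itself, only two consequences of
the form of the definition. First, an overtwisted manifold has a relatively
compact overtwisted open subset. Second, since discs lift to covering spaces,
every cover of an overtwisted manifold is overtwisted.

\begin{thm}[Casals, Murphy, and Presas \cite{CMP19}]\label{large}
Let $(O,\ker\alpha)$ be an overtwisted contact manifold, not necessarily
compact. For all sufficiently large $R$, the contact structure
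$\ker(\alpha+\rho^2d\theta)$ on $O\times\operatorname{int}D_R$ is overtwisted.
\end{thm}

A {\em Liouville domain} is a compact manifold $W$ with a 1-form $\lambda$ such
that $d\lambda$ is symplectic and the vector field $Z$ defined by
$\iota_Zd\lambda=\lambda$ points out of $W$ along $\del W$. Then
$\lambda|_{\del W}$ is a contact form, and $\del W$ is said to be
{\em Liouville fillable}, or exactly fillable.

\begin{thm}[\cite{Nie06,BEM15}; see also \cite{SSZ20}]\label{filltight}
A Liouville fillable contact manifold is tight.
\end{thm}

\begin{thm}[Weinstein \cite{Wei91}]\label{surgery}
Let $S$ be an isotropic sphere in the boundary of a Liouville domain $W$, with
trivial conformal symplectic normal bundle. One can attach a handle to $W$,
along an arbitrarily small neighborhood of $S$, and extend the Liouville form
over it, so that the result is a Liouville domain.
\end{thm}

These are the {\em Weinstein handles}. A contact manifold is {\em Weinstein
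fillable} (equivalently, Stein fillable) if it bounds a domain built from
standard balls by attaching such handles. The hypothesis of
Theorem~\ref{surgery} is no restriction for handles of index one or two.
Indeed, finitely many loops in an open subset of a contact manifold can be
homotoped within that subset to disjoint embedded isotropic circles, and a
symplectic vector bundle over a circle is trivial.

In dimension three we use the theory of convex surfaces \cite{Gir91,Hon00},
and in particular the following facts.

\begin{lem}[Giroux's criterion, see {\cite[\S3]{Hon00}}]\label{criterion}
In a tight contact 3-manifold, a convex sphere has connected dividing set, and
the dividing set of a convex disc with Legendrian boundary has no closed
component.
\end{lem}

Let $T$ be a contact solid torus whose boundary is convex and in standard
form. The tangent field $s$ of the Legendrian rulings is a nowhere zero
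section of the contact structure $\xi$ along $\del T$, whose homotopy class
does not depend on the ruling slope.

\begin{lem}[{\cite[\S4.2]{Hon00}}]\label{euler}
Let $D\subset T$ be a convex meridional disc bounded by a ruling curve, with
positive and negative regions $R_\pm$. The obstruction to extending $s$ to a
nowhere zero section of $\xi$ over $T$ is the integer $\chi(R_+)-\chi(R_-)$.
\end{lem}

\section{A solid torus with no tight proper covers}\label{tube}

We require an example in which a single overtwisted ball serves for all
proper cyclic covers at once.

\begin{dfn}
Let $P$ be a closed connected contact manifold, let $\phi:\pi_1(P)\to\Z$ be
surjective, and let $\tau$ generate the deck group of the associated infinite
cyclic cover $\widetilde P$. A {\em short overtwisted set} for $(P,\phi)$ is an
overtwisted open subset $O\subset\widetilde P$ such that
\begin{equation}
\tau^k(O)\cap O=\emptyset\qquad\text{whenever } |k|\geq 2.
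\end{equation}
\end{dfn}

Such a set embeds in $\widetilde P/\langle\tau^k\rangle$ for every $k\geq 2$.

\begin{prop}\label{seed}
There exist a closed connected Stein fillable contact 3-manifold $Y$ and a
surjection $\phi:\pi_1(Y)\to\Z$ admitting a short overtwisted set.
\end{prop}

Let $K$ be a Legendrian knot in the standard $S^3$ with Thurston--Bennequin
invariant $3$, for instance a maximal Legendrian $(2,5)$-torus knot. Let
$\nu K$ be a standard neighborhood of $K$, with meridian $\mu$ and contact
longitude $\ell$. Its boundary is convex, with two dividing curves parallel to
$\ell$. Inside $\nu K$, stabilize $K$ once positively and once negatively to
obtain a knot $K'$, and let $Y$ be the result of Legendrian surgery on $K'$.
It is Stein fillable.

The surgery slope is $\ell-3\mu$, which is the Seifert longitude. Hence
$H_1(Y)=\Z$, generated by $\mu$, and we let $\phi$ be the abelianization.
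Since $K'$ is smoothly isotopic to the core of $\nu K$, the surgery turns
$\nu K$ into a tight solid torus $T\subset Y$ with meridian $\ell-3\mu$. The
group $\pi_1(T)$ is generated by $\mu$, so $\phi$ maps it isomorphically
onto $\Z$.

Make the rulings of $\del T$ meridional, and choose a convex meridional disc
$D$ bounded by one of them. Each of the two dividing curves of $\del T$ meets
$\del D$ three times. By Lemma~\ref{criterion}, the dividing set of $D$
consists of three arcs. Label their endpoints by $\Z/6$ in cyclic order.

\begin{lem}\label{parallel}
The three arcs are parallel: there is an odd $c\in\Z/6$ such that the
endpoint $j$ is joined to the endpoint $c-j$ for every $j$.
\end{lem}

\begin{proof}
A convex meridional disc of $\nu K$ has a single dividing arc, so by
Lemma~\ref{euler} the section $s$ extends to a trivialization of $\xi$ over
$\nu K$. The knot $K$ is Legendrian isotopic in $\nu K$ to a Legendrian divide
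on the boundary, to which the rulings are transverse. Thus $K$ has rotation
number zero in this trivialization, and so does $K'$. The rotation number is
the obstruction to extending a trivialization across a Legendrian surgery
\cite[Proposition 2.3]{Gom98}. Therefore $s$ extends over $T$ as well, and
$\chi(R_+)=\chi(R_-)$ on $D$.

The arcs cut $D$ into four discs, and we have shown that two are positive and
two are negative. Three disjoint arcs in a disc are either parallel or all
adjacent to one central region. In the second case three of the four regions
have the same sign.
\end{proof}

To find an overtwisted disc we compare two lifts of $D$ along the boundary of a
cyclic cover. This technique was used by Etnyre and Ghrist \cite[\S4]{EG02}
with characteristic foliations, and by Honda \cite[\S5]{Hon00} with dividing
sets.

\begin{proof}[Proof of Proposition~\ref{seed}]
The preimage of $T$ in $\widetilde Y$ is an infinite solid cylinder,
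containing consecutive lifts $D^k$ of $D$, $k\in\Z$. For $k=1,2$, let $B_k$ be
the ball between $D^0$ and $D^k$. Let $B_0$ be the thin ball between $D^0$ and
a parallel copy of it in an invariant neighborhood. The interiors of $B_0$ and
$B_1$ embed in $T$, and so are tight.

Following the dividing curves of $\del T$ once around $T$ rotates their six
points of intersection with $\del D$ by some number $t\in\Z/6$ of steps. As
there are two dividing curves, this rotation has two orbits, so $t=\pm2$.

Round the edges of $B_k$ as in \cite[Lemma 3.11]{Hon00}, and push the resulting
convex sphere slightly into the interior. Its dividing set consists of a copy of
the dividing set of $D$ at each end, together with six arcs along the side.
These join the endpoint $j$ at the bottom to the endpoint $j+kt+e$ at the top,
where the shift $e$ caused by the rounding does not depend on $k$.

A shift by $u$ steps replaces the number $c$ of Lemma~\ref{parallel} by $c+2u$.
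So if $kt+e\equiv0\pmod 3$, then the arcs at the bottom are matched with the
arcs at the top, and the dividing set has three components. Since $t$ is prime
to $3$, this congruence holds for one of $k=0,1,2$. By Lemma~\ref{criterion} it
cannot hold for $k=0$ or $k=1$. Hence it holds for $k=2$, and the same lemma
shows that $O=\operatorname{int}B_2$ is overtwisted. Finally, $O$ is disjoint
from $\tau^k(O)$ for $|k|\geq2$, since it lies strictly between $D^0$ and $D^2$.
\end{proof}

\section{Liouville forms on products with closed surfaces}\label{products}

\begin{thm}\label{product}
Let $(W,\lambda)$ be a Liouville domain, let $\alpha=\lambda|_{\del W}$,
and let $R>0$. There exist a closed connected oriented surface $\Sigma$
containing a copy of $D_R$, and a 1-form making $W\times\Sigma$ a Liouville
domain, which restricts to $\alpha+\rho^2d\theta$ on $\del W\times D_R$.
\end{thm}

The plan is to write a positive function on $W$ as a sum of Poisson brackets,
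and to let each handle of the surface contribute one bracket to the curvature
of a connection.

\subsection{Positive sums of brackets}

Let $\dim W=2m$ and $\omega=d\lambda$. The flow of $Z$ gives a collar
$(1-\delta,1]\times\del W$ on which $\lambda=r\alpha$ and $Z=r\del_r$. Call a
smooth function $u$ on $W$ {\em homogeneous} if $Zu=u$ near $\del W$. Define the
Poisson bracket by
\begin{equation}\label{bracket}
\{u,v\}\,\omega^m=m\,du\wedge dv\wedge\omega^{m-1}.
\end{equation}
Since $\mathcal L_Z\omega=\omega$, the bracket of two homogeneous functions is
homogeneous.

\begin{lem}\label{sum}
There are homogeneous functions $u_1,v_1,\dots,u_p,v_p$ such that
$Q=\sum_i\{u_i,v_i\}$ is positive on $W$ and equals $m+1$ on $\del W$.
\end{lem}

\begin{proof}
Choose a positive function $h$ which is constant outside the collar, is a
nondecreasing function of $r$ on the collar, and equals $r$ near $\del W$.
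Then $Zh\geq0$. We claim that
\begin{equation}\label{decomp}
h\lambda=\sum_{i=1}^p u_i\,dv_i
\end{equation}
for some homogeneous functions $u_i,v_i$. Write $\alpha$ as a finite sum
$\sum_j y_j\,dx_j$, where $x_j,y_j$ are functions on $\del W$. Near $\del W$,
\[
h\lambda=r^2\alpha=\sum_j ry_j\,d(rx_j)-r\Big(\sum_j x_jy_j\Big)dr .
\]
The right side has the form (\ref{decomp}). Extend each function occurring in
it over $W$, using a cutoff equal to $1$ near $\del W$. The difference between
$h\lambda$ and the resulting sum has compact support in the interior of $W$. By
a partition of unity, this difference is a finite sum of terms $u\,dv$ with $u$
and $v$ vanishing near $\del W$. Such functions are homogeneous, and the claim
follows.

Now $m\,dh\wedge\lambda\wedge\omega^{m-1}=dh\wedge\iota_Z\omega^m=(Zh)\,\omega^m$,
so that
\[
Q\,\omega^m=m\,d(h\lambda)\wedge\omega^{m-1}=(mh+Zh)\,\omega^m .
\]
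Thus $Q=mh+Zh$ is positive, and it equals $(m+1)r$ near $\del W$.
\end{proof}

\subsection{The connection}

Let $\Sigma$ be a closed oriented surface. We consider 1-forms $A$ on
$W\times\Sigma$ which, in local oriented coordinates $(x,y)$ on $\Sigma$, read
$A=A_1dx+A_2dy$, where $A_1$ and $A_2$ may depend on the point of $W$. Put
\begin{equation}\label{curvature}
F_A=\big(\del_xA_2-\del_yA_1-\{A_1,A_2\}\big)\,dx\wedge dy,
\end{equation}
the bracket being taken along $W$.

\begin{lem}\label{fat}
Suppose that $F_A$ is everywhere a positive multiple of $dx\wedge dy$, and that
$\mathcal L_ZA=A$ near $\del W\times\Sigma$. Then $(W\times\Sigma,\lambda+A)$ is
a Liouville domain.
\end{lem}

\begin{proof}
Put $\Lambda=\lambda+A$, and let $d_W$ denote the differential along $W$. Then
\[
d\Lambda=\omega+\big(d_WA_1\wedge dx+d_WA_2\wedge dy\big)
+(\del_xA_2-\del_yA_1)\,dx\wedge dy .
\]
The square of the middle term is $-2\,d_WA_1\wedge d_WA_2\wedge dx\wedge dy$.
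Expanding, and using (\ref{bracket}), we get
\[
(d\Lambda)^{m+1}=(m+1)\,\omega^m\wedge F_A .
\]
So $d\Lambda$ is symplectic. Near the boundary, $\mathcal L_Z\Lambda=\Lambda$ and
$\Lambda(Z)=0$, whence $\iota_Zd\Lambda=\Lambda$. The Liouville field there is
therefore $Z$, which points outward.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{product}]
Take $u_i,v_i$ and $Q$ from Lemma~\ref{sum}. Let $\Sigma_0$ be a closed oriented
surface of genus $p$, with an area form $\sigma$ of total area $1$. Choose $p$
disjoint one-holed tori in $\Sigma_0$, and closed 1-forms $a_i,b_i$, supported
in the $i$th of them, with $\int a_i\wedge b_i=1$. Away from these tori choose
two small disjoint discs, with polar coordinates $(\rho,\theta)$,
$\rho\leq\rho_0$, in which $\sigma=d(\rho^2d\theta)$.

The form $\sigma-a_i\wedge b_i$ has integral zero, so
\[
\sigma-a_i\wedge b_i=d\beta_i
\]
for some 1-form $\beta_i$. On the two discs $\beta_i-\rho^2d\theta$ is closed.
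After adding an exact form to $\beta_i$ we may thus assume that
$\beta_i=\rho^2d\theta$ there. For $\epsilon>0$ define
\begin{equation}
A=\epsilon\sum_{i=1}^p(v_i\,a_i+u_i\,b_i)
+\epsilon^2\sum_{i=1}^p\{u_i,v_i\}\,\beta_i .
\end{equation}
All the coefficients are homogeneous, so $\mathcal L_ZA=A$ near the boundary.

We now evaluate (\ref{curvature}). There is no term of order $\epsilon$, because
$a_i$ and $b_i$ are closed. Forms $a_i,b_i$ with different indices have disjoint
supports, so the bracket term contributes
$\epsilon^2\sum_i\{u_i,v_i\}\,a_i\wedge b_i$ to leading order. Hence
\[
F_A=\epsilon^2\sum_{i=1}^p\{u_i,v_i\}\,(d\beta_i+a_i\wedge b_i)+O(\epsilon^3)
=\epsilon^2Q\,\sigma+O(\epsilon^3),
\]
uniformly on the compact manifold $W\times\Sigma_0$. Since $Q>0$, we may fix
$\epsilon$ so small that $F_A$ is positive. Over the two discs,
$A=\epsilon^2Q\rho^2d\theta$.

It remains to enlarge one of the discs. Let $\Sigma\to\Sigma_0$ be the $k$-fold
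cyclic cover branched at the two centers, defined by intersection numbers
modulo $k$ with an arc joining them. It is connected, and the preimage of each
disc is a disc. Give the latter the smooth structure in which $(\rho,\theta')$
are polar coordinates, where $\theta=k\theta'$. Away from the two branch points
the covering is a local diffeomorphism, so the pullback $A'$ of $A$ satisfies
the hypotheses of Lemma~\ref{fat}. Near the branch points,
\[
A'=k\epsilon^2Q\rho^2d\theta' .
\]
This extends smoothly across $\rho=0$, with
$F_{A'}=k\epsilon^2Q\,d(\rho^2d\theta')$ positive. By Lemma~\ref{fat},
$(W\times\Sigma,\lambda+A')$ is a Liouville domain.

Finally, set $\rho'=\epsilon\sqrt{k(m+1)}\,\rho$. Since $Q=m+1$ on $\del W$, the
boundary contact form over either disc is $\alpha+\rho'^2d\theta'$, for
$\rho'\leq\epsilon\sqrt{k(m+1)}\,\rho_0$. This radius exceeds $R$ when $k$ is large.
\end{proof}

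\begin{remark}
Starting from an annulus and applying Theorem~\ref{product} repeatedly, one
obtains connected Liouville domains with disconnected boundary in every even
dimension. Such domains were first found, by other methods, in \cite{McD91}
(dimension four) and \cite{MNW13} (all dimensions).
\end{remark}

\section{Covers of handlebodies}\label{handles}

Theorem~\ref{filltight} concerns compact fillings. The next observation lets us
apply it to infinite covers.

\begin{prop}\label{exhaust}
Let $V_0$ be a Liouville domain of dimension at least four, each component of
which has connected boundary, and let $V$ be obtained from $V_0$ by attaching
finitely many Weinstein handles. Let $\widehat V\to V$ be a covering, of finite
or infinite degree, which is trivial over each component of $V_0$. Then
$\del\widehat V$ is tight.
\end{prop}

\begin{proof}
Number the handles in the order in which they are attached. Each is
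contractible, so the covering is trivial over it too. Thus $\widehat V$ is a
locally finite union of compact {\em pieces}: the lifts of the components of
$V_0$, to which we assign level $0$, and the lifts of the $j$th handle, to which
we assign level $j$.

Let $C\subset\del\widehat V$ be compact. Take all the pieces that meet $C$.
Whenever a piece has been taken, take also the pieces of lower level that meet
it. Each piece meets finitely many others, and there are finitely many levels,
so only finitely many pieces are taken. Let $V_C$ be their union.

Every handle in this collection is attached to pieces of lower level in the
collection, exactly as its image is attached in $V$. Hence $V_C$, with the
lifted form, is obtained from finitely many copies of components of $V_0$ by
attaching Weinstein handles. It is a compact Liouville domain, and each of its
components has connected boundary. By Theorem~\ref{filltight}, $\del V_C$ is
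tight. By local finiteness, $V_C$ contains a neighborhood of $C$ in
$\widehat V$, so $C$ has a tight neighborhood in $\del\widehat V$. As $C$ was
arbitrary, $\del\widehat V$ is tight.
\end{proof}

The following consequence is surely known to experts. We record it to show
that ``Liouville'' cannot be replaced by ``Stein'' in our results.

\begin{cor}\label{weinstein}
A Weinstein fillable contact manifold of dimension $2n+1\geq5$ is universally
tight.
\end{cor}

\begin{proof}
A Weinstein filling $V$ has handles of index at most $n+1$. Dually, it is built
from its boundary by handles of index at least $n+1\geq3$, so
$\pi_1(\del V)\to\pi_1(V)$ is an isomorphism. Apply Proposition~\ref{exhaust} to
the universal cover of $V$, with $V_0$ a union of balls.
\end{proof}

\section{Prescribing the tight covers}\label{proofs}

\begin{thm}\label{main}
Let $n\geq 2$, let $G$ be a finitely presented group, and let $N$ be the
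normal closure of a finite subset of $G$. There is a closed, connected,
Liouville fillable contact manifold $M^{2n+1}$ with $\pi_1(M)=G$ such that,
for every subgroup $H$ of $G$,
\[
M_H \text{ is tight}\quad\Longleftrightarrow\quad N\subset H.
\]
Every tight finite cover of $M$ is Liouville fillable.
\end{thm}

We will use one copy of the following block for each normal generator of $N$.

\begin{lem}\label{block}
For each $n\geq2$ there exist a connected Liouville domain $X^{2n+2}$ with
connected boundary $P$, a compact connected submanifold $U\subset P$ of
codimension zero, and a homomorphism $\phi:\pi_1(P)\to\Z$ such that:
\begin{enumerate}
\item $P-U$ is connected, and $\pi_1(P-U)\to\pi_1(P)$ is onto;
\item $\phi$ maps $\pi_1(U)$ onto $\Z$, and the associated cyclic covers of $U$
of degrees $2,3,\dots,\infty$ are all overtwisted.
\end{enumerate}
\end{lem}

\begin{proof}
We construct inductively Liouville domains $X_j$ of dimension $2j+2$, with
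connected boundaries $P_j$, together with surjections $\phi_j:\pi_1(P_j)\to\Z$
and short overtwisted sets $O_j\subset\widetilde P_j$. Proposition~\ref{seed}
provides these for $j=1$.

Given the data for $j$, let $\alpha_j$ be the contact form on $P_j$, and lift it
to $O_j$. By Theorem~\ref{large} there is an $R$ for which
$O_j\times\operatorname{int}D_R$, with the form $\alpha_j+\rho^2d\theta$, is
overtwisted. Theorem~\ref{product}, applied with this $R$, gives a Liouville
domain $X_{j+1}=X_j\times\Sigma_j$ with boundary $P_{j+1}=P_j\times\Sigma_j$.
Let $\phi_{j+1}$ be the pullback of $\phi_j$. Then
$\widetilde P_{j+1}=\widetilde P_j\times\Sigma_j$, with the deck group acting on
the first factor, and
\[
O_{j+1}=O_j\times\operatorname{int}D_R
\]
is a short overtwisted set.

Now put $X=X_n$ and $\phi=\phi_n$, and let
$U=P_{n-1}\times D_R\subset P_{n-1}\times\Sigma_{n-1}$, where $D_R$ is the disc
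used in the last step. Property (1) holds because the complement of a disc in a
closed surface is connected and carries its fundamental group. The infinite
cyclic cover $\widetilde P_{n-1}\times D_R$ of $U$ contains $O_n$, which embeds
in each of its quotients of degree at least two over $U$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $g_1,\dots,g_q$ normally generate $N$, and let $F$ be a free group of finite
rank with a surjection onto $G$.

{\em The construction.}
Let $V_0$ be the disjoint union of a standard ball and $q$ copies
$X^{(1)},\dots,X^{(q)}$ of the block $X$. Denote the corresponding copies of $P$
and $U$ by $P^{(i)}$ and $U^{(i)}$. Join each $X^{(i)}$ to the ball by a
Weinstein 1-handle attached away from $U^{(i)}$, and attach to the ball one
further 1-handle for each free generator of $F$. Call the result $V'$, and put
$M'=\del V'$. Then
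\[
\pi_1(M')=F*\pi_1(P^{(1)})*\dots*\pi_1(P^{(q)}).
\]
Define $\psi:\pi_1(M')\to G$ to be the given surjection on $F$, and by
\begin{equation}\label{psi}
\psi(\gamma)=g_i^{\,\phi(\gamma)}\qquad\text{for }\gamma\in\pi_1(P^{(i)}).
\end{equation}
Since $\psi$ maps a finitely generated group onto a finitely presented one, its
kernel is normally generated by finitely many elements. By
Lemma~\ref{block}(1), these can be represented by loops which miss every
$U^{(i)}$, and hence by disjoint embedded isotropic circles which miss every
$U^{(i)}$. Attach Weinstein 2-handles along small neighborhoods of these
circles. We obtain a Liouville domain $V$, and we set $M=\del V$.

As $\dim M'\geq5$, the effect of these surgeries on the fundamental group is
exactly to kill the circles. So $\psi$ identifies $\pi_1(M)$ with $G$. The
contact manifolds $U^{(i)}$ are still embedded in $M$, and up to conjugation the
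map $\pi_1(U^{(i)})\to G$ is given by (\ref{psi}).

{\em The overtwisted covers.}
Suppose that $N\not\subset H$. The kernel of the action of $G$ on the cosets of
$H$ is a normal subgroup contained in $H$, so it does not contain all of the
$g_i$. Hence some $g_i$ has an orbit of size $k$ with $2\leq k\leq\infty$. By
(\ref{psi}), the components of the preimage of $U^{(i)}$ in $M_H$ correspond to
the orbits of $g_i$ on these cosets, and an orbit of size $k$ yields the
$k$-fold cyclic cover of $U^{(i)}$. This cover is overtwisted by
Lemma~\ref{block}(2), and therefore so is $M_H$.

{\em The tight covers.}
We claim that the quotient map $\pi_1(M)=G\to G/N$ factors through $\pi_1(V)$.
We have
\[
\pi_1(V')=F*\pi_1(X^{(1)})*\dots*\pi_1(X^{(q)}).
\]
Map this group to $G/N$ by using $F\to G\to G/N$ on the first factor and the
trivial homomorphism on the others. Since each $g_i$ lies in $N$, the induced map
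on $\pi_1(M')$ is $\psi$ modulo $N$. In particular it kills the attaching circles
of the 2-handles. It thus descends to a homomorphism $\pi_1(V)\to G/N$, which
induces the quotient map on $\pi_1(M)$, as claimed.

Now suppose that $N\subset H$. Then $G/N$ acts on the cosets of $H$, and so
$\pi_1(V)$ does. This action defines a covering $\widehat V\to V$ with
$\del\widehat V=M_H$. By construction the covering is trivial over each component
of $V_0$, so $M_H$ is tight by Proposition~\ref{exhaust}. If $H$ has finite
index, then $\widehat V$ is compact and is a Liouville filling of $M_H$.
\end{proof}

\begin{thm}\label{dichotomy}
Let $n\geq 2$ and let $G$ be finitely presented. If $G$ is residually finite,
then every closed tight contact $(2n+1)$-manifold with fundamental group $G$
is universally tight or virtually overtwisted. If it is not, then there is a
closed contact $(2n+1)$-manifold with fundamental group $G$ whose finite
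covers are all Liouville fillable and whose universal cover is overtwisted.
\end{thm}

\begin{proof}
The first statement is proved as in dimension three. If the universal cover is
overtwisted, it has a relatively compact overtwisted open subset $O$. Only
finitely many nontrivial $g\in G$ satisfy $g(O)\cap O\neq\emptyset$. Choose a
subgroup $H$ of finite index containing none of them. Then $O$ embeds in the
finite cover associated to $H$.

If $G$ is not residually finite, then some $g\neq1$ lies in every normal subgroup
of finite index. Its normal closure $N$ is nontrivial, and is contained in every
subgroup of finite index. Apply Theorem~\ref{main} to $G$ and $N$.
\end{proof}

For example, one may take for $G$ the Baumslag--Solitar group
$\langle a,b\mid ba^2b^{-1}=a^3\rangle$ \cite{BS62}. With Higman's group
\cite{Hig51}, which has no proper subgroup of finite index, one gets a Liouville
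fillable manifold with overtwisted universal cover and with no proper finite
covers at all.

\begin{cor}\label{notstein}
Let $n\geq2$. Every nontrivial finitely presented group is the fundamental group
of a closed Liouville fillable contact $(2n+1)$-manifold all of whose connected
covers of degree greater than one are overtwisted. Such a manifold is not
Weinstein fillable.
\end{cor}

\begin{proof}
Take $N=G$ in Theorem~\ref{main}, and apply Corollary~\ref{weinstein}.
\end{proof}

\begin{remark}
Contact manifolds with Liouville fillings but no Weinstein fillings were already
known in all these dimensions \cite{BCS15}. Corollary~\ref{notstein} obtains such
manifolds from a different obstruction. Our construction prescribes the
fundamental group of $M$, but not its diffeomorphism type. We do not know
whether every Weinstein fillable manifold of dimension at least five which is
not simply connected carries a second, Liouville fillable, contact structure
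with overtwisted universal cover.
\end{remark}

\end{document}
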